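\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caN}{\mathcal{N}}
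\newcommand{\caO}{\mathcal{O}}
\newcommand{\caX}{\mathcal{X}}

\begin{document}
\title[characteristic cycles in type A]{characteristic cycles in type A:
universality, permanents and infinite monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct normal slices in Schubert varieties for $\GL(N,\bbC)$ from
arbitrary graphs, and compute their microlocal invariants. The cohomology of
every projective variety occurs as a microlocal stalk. Every irreducible
monodromy representation in the cohomology of a general quiver Grassmannian is
the Morse local system of a simple highest weight module. Such local systems
can have infinite monodromy, already for $\GL(12,\bbC)$. For every fully
indecomposable matrix $A$, an explicit characteristic cycle multiplicity equals
$\per(A)-1$, so computing characteristic cycles is $\#\mathrm P$-hard. The same
results hold for irreducible Harish-Chandra modules for $\U(p,q)$. The
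Kashiwara-Saito singularity is the case $A=(2)$.
\end{abstract}

\maketitle

\section{introduction}

Let $\caB$ be the flag variety of $\GL(N,\bbC)$. For $w\in S_N$, let $C_w$ be
the Schubert cell, $X_w$ its closure, and $\IC_w$ the intersection cohomology
sheaf of $X_w$. Write
\[
\CC(\IC_w)=\sum_{y\le w}m_{y,w}\,[\overline{T^*_{C_y}\caB}].
\]
The integer $m_{y,w}$ is the rank of the \emph{Morse local system}
$\caM_{y,w}$, which lives on the generic conormal vectors to $C_y$. These data
control the associated varieties of simple highest weight modules. Their
analogues for real groups define the micro-packets of Adams-Barbasch-Vogan
\cite{abv}. Computing them is a long-standing problem.

Kazhdan-Lusztig \cite[\S7]{kl2} suggested that $m_{y,w}=0$ whenever $y\neq w$.
Kashiwara-Saito \cite{ksa} found a counterexample for $N=8$, and Braden
\cite{braden} explained it by a codimension one criterion. Williamson
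\cite{williamson} found the same singularity inside a cell of $S_{12}$, and
Lanini-McNamara \cite{lm} showed that any Schubert singularity can be moved
into a cell. Barchini-Somberg-Trapa \cite{bst} gave the first reducible
examples for $\U(p,q)$, using a four-dimensional relative of the
Kashiwara-Saito singularity. Baumann \cite{baumann} connected the
Kashiwara-Saito example with the quiver with one loop, and
Cunningham-Fiori-Kitt \cite{cfk} studied its vanishing cycles. In the other
direction, irreducibility is known for special families; see \cite{gjl} and its
references. These results leave open whether reducibility in type A has a few
sources which could be classified and then computed efficiently.

We show that this is not the case. Our results (Theorem \ref{t:main} and
Corollary \ref{c:main}) are as follows.
\begin{itemize}
\item The microlocalizations of the sheaves $\IC_w$ are universal: the
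cohomology of any family of projective varieties is pulled back from a direct
sum of them. At generic covectors one finds the cohomology of the general quiver
Grassmannians of every quiver.
\item Morse local systems can have infinite monodromy. For $N=12$ one of them
is the first cohomology of a family of elliptic curves. We know of no earlier
example of infinite monodromy in type A. For large $N$ it occurs for almost
every $w$.
\item Permanents occur as multiplicities, through the identity
$m_{y,w}=\per(A)-1$. Hence computing $m_{y,w}$ is $\#\mathrm P$-hard.
\end{itemize}
All of this also holds for Harish-Chandra modules for $\U(N,N)$. In particular,
unless every problem in $\#\mathrm P$ can be solved in polynomial time, their
characteristic cycle multiplicities admit no polynomial time rule. This
contrasts with the tableau algorithms for their annihilators and associated
varieties \cite{garfinkle,trapa}.

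We note two limits of these statements. Arbitrary projective varieties are
obtained at special covectors, and we do not claim that they all occur at
generic ones. Also, hardness does not exclude a combinatorial algorithm that
runs in exponential time.

The main construction is Proposition \ref{p:embedding}. It realizes rank
varieties attached to an \emph{arbitrary} bipartite graph as normal slices in
type A Schubert varieties. For quivers of type A, realizations of quiver loci as
slices go back to Zelevinsky \cite{zelevinsky}; see also \cite{kr}. The large
hypercube intervals of \cite{elpsw} are a recent related phenomenon. Once the
slices are available, we use the Fourier transform as Nakajima \cite{nakajima}
does for bipartite quivers, and the universality argument is Reineke's
\cite{reineke}. That general quiver Grassmannians can be curves of positive
genus was observed in \cite{dwz}. For hardness results in Schubert calculus, see
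\cite{narayanan,sandwich}.

The paper is organized as follows. Section \ref{s:slices} constructs the slices
and transfers them to $\U(p,q)$. Section \ref{s:main} states and proves the main
results. The step that isolates a single simple sheaf is Proposition
\ref{p:new}. In Section \ref{s:ks} we recover the Kashiwara-Saito singularity.
Throughout, varieties are complex and sheaves have coefficients in $\bbC$.

\section{normal slices}
\label{s:slices}

\subsection{Bruhat cells}
\label{s:bruhat}
Let $V$ be a vector space of dimension $N$ with a basis carrying two total
orders $<_1$ and $<_2$. Let $F_p$ be the span of the first $p$ basis vectors for
$<_1$, and $F'_q$ the span of the first $q$ for $<_2$. Take $B$ to be the
stabilizer of the flag $F$. Number the basis using $<_1$, and let $y(q)$ be the
$q$th basis vector for $<_2$. Then $F'\in C_y$.

Write $a\succ b$ if both $a>_1b$ and $a>_2b$. Let $\frs$ be the span of the
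elementary matrices $b\mapsto a$ with $a\succ b$. Then
\[
S=\{(1+x)F'\mid x\in\frs\}\simeq\frs
\]
is the usual normal slice to $C_y$ at $F'$. A neighborhood of $C_y$ is
isomorphic to $C_y\times S$, with $C_z$ corresponding to
$C_y\times(S\cap C_z)$. Moreover $S\cap C_z$ is nonempty if and only if
$z\ge y$. See \cite[Lemma A4]{kl1} and \cite[\S3]{wy}. In particular
\begin{equation}
\label{e:restrict}
\IC_w|_S[-\ell(y)]=\IC(S\cap X_w).
\end{equation}

A \emph{cut} is a pair $c=(p,q)$ with $0\le p,q\le N$. Let $c^-$ be the set of
basis vectors lying in both $F_p$ and $F'_q$. Let $c^+$ be the set of those
lying in neither, and $c^0$ the set of those in $F'_q$ but not in $F_p$. For a
flag $F''$ put
\[
\rho_c(F'')=\rank\,(F''_q\to V/F_p)-|c^0|.
\]
The sets $\{\rho_c\le r\}$ are closed and $B$-stable. For $F''=(1+x)F'$, the map
$F''_q\to V/F_p$ has columns $c^-\cup c^0$ and rows $c^0\cup c^+$. Its
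$c^0\times c^0$ block is the unipotent matrix $1+x_{00}$. Eliminating this block
gives
\begin{equation}
\label{e:schur}
\rho_c(x)=\rank\left(x_{+-}-x_{+0}(1+x_{00})^{-1}x_{0-}\right).
\end{equation}

\begin{lemma}
\label{l:recognize}
Suppose that a system of inequalities $\rho_c\le r_c$ defines a nonempty
irreducible subset of $S$. Then this subset is $S\cap X_w$ for a unique
$w\ge y$. The permutation $w$ can be found in time polynomial in $N$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the set of $z\ge y$ whose cells satisfy the inequalities. Our
subset is the union of the closed sets $S\cap X_z$ with $z\in\Pi$. Being
irreducible, it equals one of them, say $S\cap X_w$. For $z\in\Pi$, the nonempty
set $S\cap C_z$ then lies in $X_w$. Hence $\Pi$ is the Bruhat interval $[y,w]$.

To find $w$, start at $y$ and repeatedly multiply by a transposition that
increases the length and stays in $\Pi$. Membership in $\Pi$ is tested by
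counting entries of a permutation matrix. The process stops at $w$ after at most
$\binom N2$ steps.
\end{proof}

\subsection{Morse local systems}
\label{s:morse}
We use the Fourier-Sato transform $\caF$, from monodromic complexes on a vector
space $R$ to those on $R^*$. The following standard properties can be found in
\cite{brylinski} and \cite[\S3.7, \S10.3]{ksc}.
\begin{enumerate}
\item[(F1)] $\caF$ is an equivalence and preserves perverse sheaves. So it
preserves simple perverse sheaves.
\item[(F2)] For a linear subspace $R'\subset R$, it exchanges extension by zero
from $R'$ with pullback along $R^*\to(R')^*$, up to shift.
\item[(F3)] Let $Y$ be smooth and projective, and let
$\caE\subset Y\times R$ be a subbundle with annihilator
$\caE^\perp\subset Y\times R^*$. Let $\pi:\caE\to R$ and $p:\caE^\perp\to R^*$
be the projections. Then
$\caF(R\pi_*\bbC[\dim\caE])\simeq Rp_*\bbC[\dim\caE^\perp]$.
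\end{enumerate}

The conormal space to $C_y$ at $F'$ is $\frs^*$. Let $\caK$ be a complex on
$\caB$ which is constructible for the Schubert cells. Its
\emph{microlocalization} $\mu_y(\caK)$ is the complex on $\frs^*$ obtained by
applying $\caF$ to the specialization at $0$ of $\caK|_S[-\ell(y)]$
\cite[Ch.~IV]{ksc}. On a dense open subset of $\frs^*$, the perverse sheaf
$\mu_y(\IC_w)$ is a shifted local system. This is $\caM_{y,w}$. Its stalks are
the normal Morse groups of \cite[II.6.A]{gm}, and its rank is $m_{y,w}$.

If $S\cap X_w$ is a cone in $\frs$, then specialization does not change its
intersection cohomology sheaf. By \eqref{e:restrict},
\begin{equation}
\label{e:cone}
\mu_y(\IC_w)=\caF(\IC(S\cap X_w)).
\end{equation}
In this case $\caM_{y,w}$ is irreducible or zero, by (F1).

\subsection{Slices attached to graphs}
\label{s:graphs}
Fix a finite bipartite graph, with multiple edges allowed. We call its two sets
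of vertices the \emph{rows} $I$ and the \emph{columns} $J$. Let $E$ be its set
of edges, and suppose $e\in E$ joins $i(e)\in I$ to $j(e)\in J$. Let $\Gamma$ be
the quiver with vertex set $\Gamma_0=I\sqcup J\sqcup E$, whose set of arrows
$\Gamma_1$ consists of
\[
i(e)\longrightarrow e\longleftarrow j(e)\qquad(e\in E).
\]
No two arrows of $\Gamma$ can be composed.

Choose vector spaces $V_t$ for $t\in\Gamma_0$, and put
\[
R=\bigoplus_{(s\to e)\in\Gamma_1}\Hom(V_s,V_e).
\]
For $x\in R$ and $s\in I\sqcup J$, let $\rho_s(x)$ be the rank of the total map
$V_s\to\bigoplus_{s\to e}V_e$. For $e\in E$, let $\rho_e(x)$ be the rank of
$V_{i(e)}\oplus V_{j(e)}\to V_e$. Given integers $0\le r_t\le\dim V_t$, define
\[
R_r=\{x\in R\mid \rho_t(x)\le r_t\text{ for all }t\in\Gamma_0\}.
\]

Let $Y_r$ be the product of Grassmannians that parametrizes subspaces
$K_s\subset V_s$ of codimension $r_s$ for $s\in I\sqcup J$, and $U_e\subset V_e$
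of dimension $r_e$ for $e\in E$. Let $\caE_r\subset Y_r\times R$ be the
subbundle with fiber
\[
\bigoplus_{s\to e}\Hom(V_s/K_s,U_e).
\]
The projection $\pi:\caE_r\to R$ is proper with image $R_r$. So $R_r$ is an
irreducible cone.

\begin{prop}
\label{p:embedding}
Let $N=\sum_t\dim V_t$. There is a permutation $y\in S_N$ for which $R$ is a
coordinate subspace of $\frs$, with the following property. For every $r$ there
is a unique $w(r)\ge y$ with
\[
S\cap X_{w(r)}=R_r.
\]
Both $y$ and $w(r)$ can be computed in time polynomial in $N+|\Gamma_0|$.
\end{prop}

\begin{proof}
Fix total orders on $I$, on $J$ and on $E$. We define two orders on $\Gamma_0$
by listing its elements.
\begin{itemize}
\item For $<_1$, first list the rows in decreasing order. Then, for each column
$j$ in increasing order, list $j$ followed by the edges at $j$. These edges are
listed by decreasing $i(e)$, with parallel edges in increasing order.
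\item For $<_2$, first list the columns in decreasing order. Then, for each row
$i$ in increasing order, list $i$ followed by the edges at $i$. These edges are
listed by decreasing $j(e)$, with parallel edges in decreasing order.
\end{itemize}
The complete list of relations $\succ$ in $\Gamma_0$ is
\begin{equation}
\label{e:poset}
\begin{gathered}
e\succ i\iff i\le i(e),\qquad\qquad e\succ j\iff j\le j(e),\\
e\succ e'\iff i(e')<i(e)\ \text{ and }\ j(e')<j(e).
\end{gathered}
\end{equation}
Put $V=\bigoplus_tV_t$ and choose a basis of each $V_t$. Refine $<_1$ and $<_2$
to orders on the resulting basis of $V$, in such a way that they are opposite on
each $V_t$. This defines $y$, and
\[
\frs=\bigoplus_{t\succ s}\Hom(V_s,V_t)\supset R.
\]

We use only cuts that fall between the blocks $V_t$, so we regard $c^\pm$ as
subsets of $\Gamma_0$. Say that $c$ \emph{separates} an arrow $s\to e$ if
$s\in c^-$ and $e\in c^+$. We need three kinds of cuts.
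\begin{enumerate}
\item For $s\in I\sqcup J$, cut immediately after $s$ in both orders, and call
this cut $c_s$. Then $c_s^-=\{s\}$ and $c_s^+=\{t\succ s\}$. So $c_s$ separates
exactly the arrows at $s$.
\item For $e\in E$, cut immediately before $e$ in both orders, and call this cut
$c_e$. Then $c_e^-=\{t\prec e\}$ and $c_e^+=\{e\}\cup\{e'\succ e\}$. If
$e'\succ e$, then by \eqref{e:poset} neither end of $e'$ is $\prec e$. So $c_e$
separates exactly the arrows at $e$.
\item For $e\in E$, cut immediately before $j(e)$ in $<_1$ and immediately
before $i(e)$ in $<_2$, and call this cut $b_e$. Then
\begin{align*}
b_e^-&=\{t\prec e\}\setminus\{i(e),j(e)\},\\
b_e^+&=\{e'\mid i(e')\ge i(e),\ j(e')\ge j(e)\}.
\end{align*}
So $b_e$ separates no arrow.
\end{enumerate}

If $x\in R$, then any product of two blocks of $x$ is zero. So \eqref{e:schur}
becomes $\rho_c(x)=\rank(x_{+-})$. It follows that
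\begin{equation}
\label{e:ranks}
\rho_{b_e}(x)=0,\qquad \rho_{c_t}(x)=\rho_t(x)\qquad(x\in R).
\end{equation}

Conversely, let $x\in\frs\setminus R$. Among the nonzero blocks
$x_{et}:V_t\to V_e$ that do not correspond to arrows, choose one for which the
distance from $t$ to $e$ in $<_1$ is minimal. Here $e$ is an edge, by
\eqref{e:poset}. We have $t\in b_e^-$ and $e\in b_e^+$. For the cut $b_e$, the
$(e,t)$ block of the matrix in \eqref{e:schur} is
\[
x_{et}+\sum\pm\,x_{eu_l}\cdots x_{u_2u_1}x_{u_1t},
\]
where the sum is over certain chains $t\prec u_1\prec\dots\prec u_l\prec e$ with
$l\ge1$. By minimality, each factor in such a product is zero or corresponds to
an arrow. Since arrows cannot be composed, all the products vanish. Thus
$\rho_{b_e}(x)\ne0$.

Together with \eqref{e:ranks}, this shows that $R_r$ is defined in $S$ by the
inequalities $\rho_{b_e}\le0$ and $\rho_{c_t}\le r_t$. Now apply Lemma
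\ref{l:recognize}.
\end{proof}

By \eqref{e:cone} and (F2), up to shift,
\begin{equation}
\label{e:mu}
\mu_y(\IC_{w(r)})\text{ is the pullback of }\caF(\IC(R_r))
\text{ along }\frs^*\to R^*.
\end{equation}
Write $\caM_r$ for the generic local system of $\caF(\IC(R_r))$ on $R^*$. It is
irreducible or zero, and it pulls back to $\caM_{y,w(r)}$.

\subsection{$K$ orbits}
\label{s:korbits}
Let $V_+=V_-=\bbC^N$ and $K=\GL(V_+)\times\GL(V_-)$. By localization, the
intersection cohomology sheaf of the closure of a $K$ orbit on the flag variety
of $V_+\oplus V_-$ corresponds to an irreducible Harish-Chandra module for
$\U(N,N)$ with trivial infinitesimal character. The next lemma is well known.

\begin{lemma}
\label{l:upq}
There are $K$ orbits $Q_w$, for $w\in S_N$, such that $S$ is a normal slice to
$Q_y$ and $S\cap\overline{Q_w}=S\cap X_w$. The orbit $Q_w$ is parametrized by
the involution that exchanges $w(q)$ with $N+q$ for $1\le q\le N$.
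\end{lemma}

\begin{proof}
Consider the open set of flags whose $N$-dimensional member meets $V_+$ and
$V_-$ trivially. The group $K$ acts transitively on such $N$-planes. The
stabilizer of the diagonal $\Delta$ is the diagonal $\GL(N,\bbC)$. A flag
through $\Delta$ is a pair of flags, one in $\Delta$ and one in
$(V_+\oplus V_-)/\Delta$. Hence the open set is
\[
K\times^{\GL(N,\bbC)}(\caB\times\caB)=K\times^B\caB.
\]
Take $Q_w=K\times^BC_w$. Its parameter is read off from the pair of coordinate
flags in relative position $w$.
\end{proof}

\section{main results}
\label{s:main}

Let $Q$ be a finite quiver, possibly with loops and multiple arrows, and let
$k\le d$ be dimension vectors. For $M\in\Rep(Q,d)$, let $\Gr_k(M)$ be the
variety of subrepresentations of $M$ of dimension $k$. Over a dense open subset
of $\Rep(Q,d)$, the groups $H^l(\Gr_k(M))$ form local systems.

A nonzero square matrix with nonnegative integer entries is \emph{fully
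indecomposable} if every nonempty proper set $I'$ of rows has nonzero entries in
more than $|I'|$ columns. Write $|A|$ for the sum of the entries of $A$.

\begin{theorem}
\label{t:main}
\begin{enumerate}
\item[(a)] Let $T$ be an affine variety, $\caX\subset\bbP^n\times T$ a closed
subvariety, and $f:\caX\to T$ the projection. Then there are a permutation $y$,
a finite direct sum $\caK$ of shifts of sheaves $\IC_w$, and a morphism
$g:T\to\frs^*$ such that
\[
g^*\mu_y(\caK)\simeq Rf_*\bbC.
\]
In particular, the cohomology of any projective variety is a stalk of some
$\mu_y(\caK)$.

\item[(b)] Let $\caL$ be an irreducible constituent of one of the local systems
$H^l(\Gr_k(M))$, and put
\[
N=3\sum_{v\in Q_0}d_v+\sum_{(u\to v)\in Q_1}d_u.
\]
Then there are $y,w\in S_N$ such that $\caM_{y,w}$ is the pullback of $\caL$
along a dominant rational map with irreducible general fiber. In particular
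$m_{y,w}=\rank\,\caL$, and the two monodromy groups coincide.

\item[(c)] Let $A$ be a fully indecomposable $n\times n$ matrix, and put
$N=3|A|+2n$. Then there are $y,w\in S_N$, computable in time polynomial in $N$,
such that
\[
m_{y,w}=\per(A)-1.
\]

\item[(d)] Let $a\ge3$ and $N=3a+3$. Then there are $y,w\in S_N$ such that
$\caM_{y,w}$ is the first cohomology of a family of smooth curves of genus
$\binom{a-1}2$. It is irreducible and has infinite monodromy. For $a=3$ one can
take
\begin{align*}
y&=(6,5,4,3,2,1,12,11,10,9,8,7),\\
w&=(12,6,5,10,3,2,11,8,9,4,7,1),
\end{align*}
and then $m_{y,w}=2$.
\end{enumerate}
\end{theorem}

In the next statement, hardness is with respect to polynomial time Turing
reductions, and permutations are given in one-line notation.

\begin{corollary}
\label{c:main}
\begin{enumerate}
\item[(a)] Computing $m_{y,w}$ is $\#\mathrm P$-hard. This remains true if $y$
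and $w$ are required to lie in the same right cell.
\item[(b)] Theorem \ref{t:main} holds with the Schubert cells $C_w$ replaced by
the $K$ orbits $Q_w$. In particular, computing the multiplicities in the
characteristic cycles of irreducible Harish-Chandra modules for $\U(N,N)$ is
$\#\mathrm P$-hard.
\item[(c)] For all but an exponentially small proportion of $w\in S_n$, some
$\caM_{y,w}$ has infinite monodromy. In particular, almost all characteristic
cycles in type A are reducible.
\end{enumerate}
\end{corollary}

\subsection{The Fourier transform of a rank variety}
\label{s:fourier}
We keep the notation of Section \ref{s:graphs}. The trace pairing identifies
$R^*$ with $\bigoplus_{s\to e}\Hom(V_e,V_s)$. The fiber of
$p:\caE_r^\perp\to R^*$ over $\xi=(\xi_{se})$ is
\begin{equation}
\label{e:fiber}
Z_\xi=\{(K_s,U_e)\in Y_r\mid \xi_{se}(U_e)\subset K_s
\text{ for every arrow }s\to e\}.
\end{equation}
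The following argument is that of \cite{nakajima}, in our setting.

\begin{lemma}
\label{l:decomposition}
The complex $R\pi_*\bbC$ is a direct sum of shifts of sheaves $\IC(R_{r'})$ with
$r'\le r$. The complex $Rp_*\bbC$ is a direct sum of shifts of the corresponding
sheaves $\caF(\IC(R_{r'}))$.
\end{lemma}

\begin{proof}
Let $R^\circ_{r'}$ be the set where $\rho_t=r'_t$ for all $t$. It is isomorphic
to an open subset of $\caE_{r'}$. So, if it is nonempty, it is smooth and
connected with closure $R_{r'}$. Over it, $\pi$ is a fiber product of Grassmann
bundles. Hence each $R^l\pi_*\bbC$ is constant on $R^\circ_{r'}$.

By the decomposition theorem \cite{bbd}, $R\pi_*\bbC$ is a sum of shifts of
simple perverse sheaves. Take one of them, and let $R^\circ_{r'}$ be the stratum
that contains the generic point of its support. The cohomology sheaves of this
summand are constant on $R^\circ_{r'}$, since they are direct summands of
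constant sheaves. So its support is $R_{r'}$ and its generic local system is
trivial. This proves the first assertion. The second follows from (F3).
\end{proof}

\subsection{Proof of Theorem \ref{t:main}(a) and (b)}
\label{s:proofab}
We attach a bipartite graph to $Q$. Each $v\in Q_0$ gives a row $v'$, a column
$v''$, and an edge $e_v$ joining them. Each arrow $\alpha:u\to v$ gives an edge
$e_\alpha$ joining $u'$ to $v''$. Put
\[
V_{v'}=V_{v''}=V_{e_v}=\bbC^{d_v},\qquad V_{e_\alpha}=\bbC^{d_u}.
\]
The total dimension is the number $N$ in (b). Choose $r$ so that $K_{v'}$,
$K_{v''}$ and $U_{e_v}$ have dimension $k_v$, and $U_{e_\alpha}$ has dimension
$k_u$.

Let $\Omega\subset R^*$ be the open set where all the maps $\xi_{v'e_v}$,
$\xi_{v''e_v}$ and $\xi_{u'e_\alpha}$ are invertible. For $\xi\in\Omega$, define
$M(\xi)\in\Rep(Q,d)$ by
\[
M(\xi)_\alpha=\xi_{v'e_v}\,\xi_{v''e_v}^{-1}\,\xi_{v''e_\alpha}\,
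\xi_{u'e_\alpha}^{-1}:\ V_{u'}\longrightarrow V_{v'}.
\]
The map $\xi\mapsto M(\xi)$ makes $\Omega$ the product of $\Rep(Q,d)$ with a
product of general linear groups. At a point of $Z_\xi$, the inclusions in
\eqref{e:fiber} that involve the invertible maps are equalities. So the
subspaces $K_{v'}$ determine all the others, and the remaining conditions read
$M(\xi)_\alpha K_{u'}\subset K_{v'}$. Therefore
\begin{equation}
\label{e:grass}
\caE_r^\perp|_\Omega\text{ is the pullback of the family }\Gr_k(M)
\text{ along }\Omega\to\Rep(Q,d).
\end{equation}

Since the fibers of this map are connected, the pullback of $\caL$ is
irreducible. By \eqref{e:grass} it is a constituent of $R^lp_*\bbC$ on a dense
open set. By Lemma \ref{l:decomposition} it is one of the local systems
$\caM_{r'}$. Part (b) now follows from \eqref{e:mu}, with $w=w(r')$.

For (a) we use the construction of \cite{reineke} in families. Choose forms
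$f_1,\dots,f_m$ of a common degree $h\ge2$, with coefficients in $\bbC[T]$, that
cut out $\caX$. Let $Q$ have three vertices. For $\tau\in T$, let $M^\tau$ be the
representation with spaces
\[
M_0=\Sym^h\bbC^{n+1},\qquad M_1=\Sym^{h-1}\bbC^{n+1},\qquad M_2=\bbC.
\]
Its arrows are the $n+1$ contractions $M_0\to M_1$ with the coordinate
functions, and the $m$ linear forms $f_l(\tau):M_0\to M_2$. A nonzero symmetric
tensor whose contractions span a line is a pure power. Hence the
subrepresentations of dimension $k=(1,1,0)$ are exactly the triples
$(\bbC z^h,\bbC z^{h-1},0)$ with $[z]\in f^{-1}(\tau)$. This gives a proper
bijective morphism over $T$, and hence a homeomorphism, from $\caX$ to the family
$\Gr_k(M^\tau)$.

Lift $\tau\mapsto M^\tau$ to a morphism $T\to\Omega$ by taking all the
invertible maps to be the identity. Lift it further to $g:T\to\frs^*$ by a linear
section of $\frs^*\to R^*$. By Lemma \ref{l:decomposition} and \eqref{e:mu},
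there is a sum $\caK$ of shifts of sheaves $\IC_{w(r')}$ such that
$\mu_y(\caK)$ is the pullback of $Rp_*\bbC$. Proper base change and
\eqref{e:grass} give $g^*\mu_y(\caK)\simeq Rf_*\bbC$. \qed

\subsection{Rank one conditions}
\label{s:rankone}
Part (b) does not say which $w$ carries a given constituent. For (c) and (d) we
need to know this. Assume from now on that every $V_t$ is nonzero, that every
vertex of $\Gamma$ lies on an arrow, and that $r_t=1$ for all $t$. Then
\[
Y=Y_r=\prod_{t\in\Gamma_0}\bbP^{\dim V_t-1}.
\]
Each arrow $\alpha:s\to e$ gives a globally generated line bundle
$L_\alpha=\Hom(U_e,V_s/K_s)$ on $Y$. It has degree one on the factors $s$ and
$e$, and degree zero on the others. The space $\Hom(V_e,V_s)$ is its space of
sections, and $Z_\xi$ is the common zero locus of the sections $\xi_{se}$. For
general $\xi$ it is smooth of dimension
\[
\delta=\dim Y-|\Gamma_1|,
\]
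or empty. We assume $\delta\ge0$.

For $t\in\Gamma_0$, let $Z_\xi[t]\supset Z_\xi$ be the zero locus of the
sections attached to the arrows \emph{not} at $t$. By Bertini's theorem it is
also smooth for general $\xi$.

\begin{prop}
\label{p:new}
For general $\xi$, and compatibly with monodromy,
\[
(\caM_r)_\xi\simeq H^\delta(Z_\xi)\Big/\sum_{t\in\Gamma_0}
\im\left(H^\delta(Z_\xi[t])\to H^\delta(Z_\xi)\right).
\]
\end{prop}

\begin{proof}
Under our assumptions $\pi:\caE_r\to R_r$ is birational. So $\IC(R_r)$ occurs in
$R\pi_*\bbC[\dim\caE_r]$ exactly once, and without shift. We have
$\dim\caE_r^\perp-\dim R^*=\delta$. By (F3) and Lemma \ref{l:decomposition}, on
a dense open subset of $R^*$,
\[
R^\delta p_*\bbC=\caM_r\oplus\caM',
\]
where $\caM'$ is a sum of local systems $\caM_{r'}$ with $r'\le r$ and
$r'\ne r$. Let $\caN$ be the local subsystem given by the sum of the images in
the statement. It suffices to prove that $\caN=\caM'$.

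Let $R[t]\subset R$ be the subspace where the arrows at $t$ vanish, and let
$q_t:R^*\to R[t]^*$ be the projection. The variety $Z_\xi[t]$ depends only on
$q_t(\xi)$.

If $r'\neq r$, then $r'_t=0$ for some $t$, and so $R_{r'}\subset R[t]$. By (F2),
$\caM_{r'}$ is a pullback along $q_t$. Hence each copy of its stalk in
$H^\delta(Z_\xi)$ consists of invariants for the monodromy along the fiber
$\Phi$ of $q_t$ through $\xi$. The variety $p^{-1}(\Phi)$ is a vector bundle
over the smooth variety $Z_\xi[t]$. By the global invariant cycle theorem
\cite[4.1.1]{deligne}, these invariants come from a smooth compactification of
$p^{-1}(\Phi)$. They therefore come from
$H^\delta(p^{-1}(\Phi))=H^\delta(Z_\xi[t])$. This proves $\caM'\subset\caN$.

Suppose the inclusion is strict. Then $\caN$ meets $\caM_r$ nontrivially, and so
contains it, since $\caM_r$ is irreducible. The image of $H^\delta(Z_\xi[t])$ is
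a quotient of a pullback along $q_t$, and $q_t$ has connected fibers. So every
irreducible constituent of $\caN$ is generically a pullback along some $q_t$.
If this holds for $\caM_r$, then its intersection cohomology extension
$\caF(\IC(R_r))$ is a pullback along $q_t$. By (F2) we get $R_r\subset R[t]$.
This is false, because $\rho_t=1$ at a general point of $R_r$.
\end{proof}

We compute the terms in Proposition \ref{p:new} with the Koszul complex. For
$\Sigma\subset\Gamma_1$ put $L_\Sigma=\bigotimes_{\alpha\in\Sigma}L_\alpha$. Call
a nonempty set $\Sigma$ \emph{saturated} if each vertex $t$ met by $\Sigma$ lies
on at least $\dim V_t$ arrows of $\Sigma$. Put
\[
\kappa(\Sigma)=\sum_{t\text{ met by }\Sigma}(\dim V_t-1).
\]

\begin{lemma}
\label{l:koszul}
Let $\Theta\subset\Gamma_1$, and let $Z$ be the zero locus of general sections
of the bundles $L_\alpha$ with $\alpha\in\Theta$. Suppose that no saturated
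$\Sigma\subset\Theta$ has $\kappa(\Sigma)-|\Sigma|=l$. If $l=0$, then $Z$ is
connected or empty. If $l=1$, then $H^1(Z,\bbC)=0$.
\end{lemma}

\begin{proof}
The Koszul resolution of $\caO_Z$ gives a spectral sequence converging to
$H^*(Z,\caO_Z)$. Its first page in total degree $l$ is
\begin{equation}
\label{e:koszul}
\bigoplus_{\Sigma\subset\Theta}H^{l+|\Sigma|}(Y,L_\Sigma^{-1}).
\end{equation}
The empty set contributes $\bbC$ in total degree $0$, and nothing else. For
$m>0$, the line bundle $\caO(-m)$ on $\bbP^n$ has cohomology only if $m\ge n+1$,
and then only in degree $n$. By the K\"unneth formula, for $\Sigma$ nonempty,
$L_\Sigma^{-1}$ has cohomology only if $\Sigma$ is saturated, and then only in
degree $\kappa(\Sigma)$. So $h^0(\caO_Z)\le1$ in the first case, and
$h^1(\caO_Z)=0$ in the second. Since $Z$ is smooth and projective, the lemma
follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}(c)}
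\label{s:proofc}
Let $I$ and $J$ be the rows and columns of $A$, and join $i$ to $j$ by $A_{ij}$
edges. Let $a_i$ be the sum of row $i$. Put
\[
\dim V_i=a_i,\qquad\dim V_j=2,\qquad\dim V_e=2.
\]
The total dimension is $3|A|+2n$. Let $y$ and $w=w(r)$ be given by Proposition
\ref{p:embedding}. We have
\[
\dim Y=(|A|-n)+n+|A|=2|A|=|\Gamma_1|,
\]
so $\delta=0$. For general $\xi$, the scheme $Z_\xi$ is finite and reduced. Let
$h_t$ be the hyperplane class of the factor $t$. Integrating first over the
projective lines indexed by $E$, we find
\[
|Z_\xi|=\int_Y\prod_{e\in E}(h_{i(e)}+h_e)(h_{j(e)}+h_e)
=\Big[\prod_{i}h_i^{a_i-1}\prod_jh_j\Big]\prod_{e\in E}(h_{i(e)}+h_{j(e)}),
\]
where the brackets denote a coefficient. A term contributing to this coefficient
is specified by the set of edges at which $h_{j(e)}$ is chosen. This set must
contain exactly one edge at each column and exactly one at each row. So it is a
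perfect matching, and $|Z_\xi|=\per(A)$. This number is positive by Hall's
theorem.

Now let $\Sigma$ be saturated. Since $\dim V_e=2$, it consists of both arrows at
each edge in some set $E'$. Let $I'$ and $J'$ be the sets of rows and columns met
by $E'$. Since $\dim V_i=a_i$, the set $E'$ contains all the edges at each row
in $I'$. Therefore
\[
\kappa(\Sigma)-|\Sigma|=\big(|E'|-|I'|\big)+|J'|+|E'|-2|E'|=|J'|-|I'|.
\]
If $\Sigma\ne\Gamma_1$, then $I'\ne I$. This number is then positive, because $A$
is fully indecomposable. By Lemma \ref{l:koszul}, each $Z_\xi[t]$ is connected.
So the image of $H^0(Z_\xi[t])$ in $H^0(Z_\xi)$ is the line of constant
functions. Proposition \ref{p:new} gives
\[
m_{y,w}=\rank\,\caM_r=\per(A)-1.\qed
\]

\subsection{Proof of Theorem \ref{t:main}(d)}
\label{s:proofd}
Take one row $i$ and one column $j$, joined by $a$ edges, and put
\[
\dim V_i=3,\qquad\dim V_j=a,\qquad\dim V_e=2.
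\]
Then $N=3a+3$ and $Y=\bbP^2\times\bbP^{a-1}\times(\bbP^1)^a$. There are $2a$
arrows, so $\delta=1$.

A saturated set contains both arrows at some edge. So it meets $j$, and hence
contains all $a$ arrows at $j$. It must then be all of $\Gamma_1$. By Lemma
\ref{l:koszul}, $H^1(Z_\xi[t])=0$ for every $t$. Proposition \ref{p:new} shows
that $\caM_r$ is the whole of $R^1p_*\bbC$.

For $Z_\xi$ itself, the only nonzero terms in \eqref{e:koszul} come from the
empty set, in total degree $0$, and from $\Gamma_1$, in total degree $1$. There
is no differential between them. So $Z_\xi$ is a connected curve, of genus
\[
h^2(\bbP^2,\caO(-a))\cdot h^{a-1}(\bbP^{a-1},\caO(-a))\cdot
h^1(\bbP^1,\caO(-2))^a=\binom{a-1}2>0.
\]

The local system $\caM_r$ is irreducible by (F1). Suppose its monodromy were
finite. It would then become constant on a finite \'etale cover. By the theorem
of the fixed part \cite[4.1.2]{deligne}, the Hodge subbundle $H^{1,0}$ would be
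flat. This would be a proper nonzero local subsystem of $\caM_r$, which is
impossible.

Finally let $a=3$. Number the basis $v_1,\dots,v_{12}$ so that the blocks are
\[
\{1,2,3\},\quad\{4,5,6\},\quad\{7,8\},\quad\{9,10\},\quad\{11,12\}.
\]
The order $<_2$ gives the stated $y$. Take a general $x\in R_r$, and perform
column reduction on $(1+x)v_{y(1)},\dots,(1+x)v_{y(12)}$, recording the last
nonzero row of each new column. This gives the stated $w$. As a check,
$\ell(w)-\ell(y)=43-30=13=\dim\caE_r$. \qed

\subsection{Proof of Corollary \ref{c:main}}
\label{s:proofcor}
(a) Computing the permanent of a matrix $A$ with entries $0$ and $1$ is
$\#\mathrm P$-hard \cite{valiant}. In polynomial time, we can either verify that
$\per(A)=0$ or permute the columns so that the diagonal entries equal $1$. In
the second case, consider the directed graph with adjacency matrix $A$. Its
strongly connected components put $A$ in block triangular form, with fully
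indecomposable diagonal blocks $A_1,\dots,A_l$. Let $(y_b,w_b)$ be the pair
attached to $A_b$ by Theorem \ref{t:main}(c). Then
\[
\per(A)=\prod_{b=1}^l(m_{y_b,w_b}+1),
\]
which proves the first assertion.

Given $y\le w$ in $S_N$, Lanini-McNamara \cite[Theorem 1.1 and \S4.1]{lm}
construct $y'\le w'$ in a common right cell of $S_{N'}$ with
$m_{y',w'}=m_{y,w}$. They show that $N'\le N(N+1)/2$. Their construction has
fewer than $N$ steps, each of which compares two Robinson-Schensted tableaux. So
it runs in polynomial time, and the second assertion follows. The multiplicities
within a cell are those which determine the associated varieties of simple
highest weight modules; see \cite[\S1]{williamson}.

(b) Microlocalization along an orbit is computed on a normal slice. So this
follows from Lemma \ref{l:upq}.

(c) Let $\tau<\sigma$ be the pair in $S_{12}$ from Theorem \ref{t:main}(d).
Suppose that the values of $w\in S_n$ in some twelve consecutive positions are in
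the same relative order as $\sigma$. Let $P\supset B$ be the parabolic subgroup
corresponding to these positions. Then $w=w'\sigma$, with $w'$ minimal in its
coset.

The preimage in $\caB$ of the cell $Bw'P/P$ is the product of this cell with the
flag variety $P/B$ of $\GL(12,\bbC)$. The product is compatible with Schubert
cells, and it contains an open subset of $X_w$. So $\caM_{w'\tau,w}$ is a
pullback of $\caM_{\tau,\sigma}$ along a linear projection, and has infinite
monodromy.

For a uniformly random $w$, the relative orders in $\lfloor n/12\rfloor$
disjoint windows are independent. Hence the proportion of $w$ with no such window
is at most $(1-1/12!)^{\lfloor n/12\rfloor}$. \qed

\subsection{Relation with the Kashiwara-Saito singularity}
\label{s:ks}
Take $A=(2)$ in Theorem \ref{t:main}(c). The graph has one row $i$, one column
$j$ and two edges $e,e'$, and all four spaces have dimension $2$. The
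permutations are $y=43218765$ and $w=84627351$.

Write $x^\#$ for the adjugate of a $2\times2$ matrix $x$. If $x$ has rank one,
then $x^\#$ has kernel $\im\,x$ and image $\ker x$. Put
\[
(A_0,A_1,A_2,A_3)=(x_{ei},\ x_{ej}^\#,\ x_{e'j},\ x_{e'i}^\#).
\]
The four rank conditions that define $R_r$ become
\[
\det A_l=0,\qquad A_{l+1}A_l=0\qquad(l\in\mathbb Z/4).
\]
After transposing, these are the equations of the Kashiwara-Saito singularity
\cite[\S3.3]{williamson}. Theorem \ref{t:main}(c) gives $m_{y,w}=1$.

The same data arise in Section \ref{s:proofab} from the quiver with one loop,
with $d=2$ and $k=1$. Thus $Z_\xi$ consists of the two eigenlines of a general
$2\times2$ matrix, and $\caM_{y,w}$ is the sign character of the monodromy that
exchanges them. The Kashiwara-Saito example is therefore the smallest
nontrivial case of Theorem \ref{t:main}(c).

\end{document}
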